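\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{example}{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Oc}{\overline{\Omega}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\zb}{\overline{z}}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title[The $\overline{\partial}$-equation on H\"older domains in $\mathbb{C}^2$]{Smooth
solvability of the $\overline{\partial}$-equation on pseudoconvex domains with
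H\"older boundary in $\mathbb{C}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\Omega$ be a bounded pseudoconvex domain in $\mathbb{C}^2$ whose boundary is
locally the graph of a H\"older continuous function, of any exponent. We prove that
every $\overline{\partial}$-closed $(0,1)$-form that is smooth on $\overline{\Omega}$
equals $\overline{\partial}u$ for some $u\in C^{\infty}(\overline{\Omega})$. We also
prove that H\"older continuity is the exact threshold: every other modulus of
continuity allows a domain on which such a form has no bounded solution.
\end{abstract}
\maketitle

Kohn's global regularity theorem (\cite{Kohn73}, see also \cite[Chapter 6]{ChenShaw})
says that on a bounded pseudoconvex domain $\Om\subset\C^n$ with $C^{\infty}$ boundary,
the equation $\dbar u=f$ has a solution in $C^{\infty}(\Oc)$ whenever $f$ is
$\dbar$-closed and smooth on $\Oc$. It is the main general source of holomorphic
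functions with good boundary behavior. For instance, Catlin \cite{Catlin80} and Hakim
and Sibony \cite{HakimSibony80} deduced from it that $\Om$ is the domain of existence
of a function in $C^{\infty}(\Oc)$.

The conclusion of the theorem makes sense on any domain, but Kohn's proof
differentiates the $\dbar$-Neumann problem along the boundary arbitrarily often.
This leads to the following problem.

\begin{question}\label{Question}
Suppose that the boundary of a bounded pseudoconvex domain is locally the graph of a
continuous function. How regular must this function be for Kohn's theorem to hold?
\end{question}

Positive answers are known under extra geometric hypotheses. Dufresnoy
\cite{Dufresnoy79} proved solvability when $\Oc$ has a basis of Stein neighborhoods
satisfying a quantitative condition. Such a basis can fail to exist even for smooth
domains \cite{DiederichFornaess77}. Michel and Shaw \cite{MichelShaw99} treated
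transversal intersections of smooth pseudoconvex domains. For general pseudoconvex
domains of finite smoothness, Harrington \cite{Harrington09} obtained Sobolev estimates
in a range of indices limited by the smoothness of the boundary.

More is known about rough domains when no regularity is asked of the solution at the
boundary. Laurent-Thi\'ebaut and Shaw \cite{LTShaw19} characterized pseudoconvex
Lipschitz domains in $\C^2$ by the $\dbar$-problem with support in $\Oc$. Chen
\cite{Chen21} showed that bounded pseudoconvex domains with H\"older boundary are
hyperconvex (see \cite{WangYang26} for continuous boundaries). We know of no published
version of Kohn's theorem that covers all pseudoconvex domains with H\"older boundary
in any dimension $n\geq 2$. In this paper we answer Question \ref{Question} in $\C^2$.
Higher dimensions are not treated.

\section{Main Results}
We begin with the terminology. A \emph{modulus of continuity} is a continuous,
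increasing, concave function $\omega:[0,\infty)\to[0,\infty)$ that vanishes only at
$0$. A bounded domain $\Om\subset\C^2$ has \emph{boundary of class $C^{\omega}$} if
near each boundary point, in suitable unitary coordinates,
\begin{equation}\label{EqGraph}
\Om=\{z:\re z_1<\gamma(\im z_1,z_2)\},
\end{equation}
where $|\gamma(x)-\gamma(x')|\leq C\omega(|x-x'|)$. Here $\omega$ always denotes a
modulus, and no real analyticity is implied. When $\omega(r)=r^{\alpha}$ with
$0<\alpha\leq 1$, we say that $\Om$ has \emph{H\"older boundary of exponent $\alpha$}.

For $0\leq k\leq\infty$, the space $C^k(\Oc)$ consists of the restrictions to $\Om$
of functions in $C^k(\C^2)$, and $C^k_{(0,1)}(\Oc)$ is the space of $(0,1)$-forms
with such coefficients. We write $A^{\infty}(\Om)=\mathcal{O}(\Om)\cap C^{\infty}(\Oc)$.

\begin{theorem}\label{ThmMain}
Let $\Om$ be a bounded pseudoconvex domain in $\C^2$ with H\"older boundary of
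exponent $\alpha\in(0,1]$, and let $f$ be a $\dbar$-closed $(0,1)$-form on $\Om$.
\begin{itemize}
\item[i.] If $f\in C^{\infty}_{(0,1)}(\Oc)$, then $\dbar u=f$ has a solution
$u\in C^{\infty}(\Oc)$.
\item[ii.] If $l\geq 0$ and $k\geq 2+(l+4)/\alpha$ are integers and
$f\in C^{k}_{(0,1)}(\Oc)$, then $\dbar u=f$ has a solution $u\in C^{l}(\Oc)$.
\end{itemize}
\end{theorem}

Example \ref{ExWorm} gives domains covered by Theorem \ref{ThmMain} that are neither
Lipschitz nor approximable from outside by Stein domains. Example \ref{ExTriangle}
shows that a single boundary point at which \eqref{EqGraph} fails can destroy the
conclusion.

\begin{example}\label{ExWorm}
Take a worm domain whose closure has no Stein neighborhood basis. The obstruction
found in \cite{DiederichFornaess77} is a compact subset of the closure that misses
some strongly pseudoconvex boundary point. Place this point at the origin, and let
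$\rho$ be a strictly plurisubharmonic local defining function with
$\partial\rho/\partial x_1>0$. Replace $\rho$ by $\rho+\ep\chi^2|z_2|^{\alpha}$, where
$0<\alpha<1$ and $\chi$ is a cutoff function with small support that equals $1$ near
$0$. For small $\ep>0$ the new function is plurisubharmonic. The new domain has
H\"older boundary with a cusp, and it retains the obstruction.
\end{example}

\begin{example}\label{ExTriangle}
The Hartogs triangle $\{|z_1|<|z_2|<1\}$ is pseudoconvex and has Lipschitz boundary
away from the origin. Chaumat and Chollet \cite{ChaumatChollet91} showed that the
conclusion of Theorem \ref{ThmMain}.i fails on it.
\end{example}

Our second result shows that the H\"older hypothesis cannot be weakened.

\begin{theorem}\label{ThmSharp}
Let $\omega$ be a modulus of continuity such that $\omega(r)=O(r^{\alpha})$, as
$r\to0$, holds for no $\alpha>0$. Then there are a bounded pseudoconvex domain
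$\Om\subset\C^2$ with boundary of class $C^{\omega}$ and a $\dbar$-closed form
$f\in C^{\infty}_{(0,1)}(\Oc)$ such that $\dbar u=f$ has no bounded solution on $\Om$.
\end{theorem}

Together the two theorems settle Question \ref{Question} in dimension two.

\begin{corollary}
For a modulus of continuity $\omega$, the following are equivalent:
\begin{itemize}
\item[i.] the conclusion of Kohn's theorem holds on every bounded pseudoconvex domain
in $\C^2$ with boundary of class $C^{\omega}$;
\item[ii.] $\omega(r)=O(r^{\alpha})$ as $r\to 0$, for some $\alpha>0$.
\end{itemize}
\end{corollary}

Section \ref{SecBackground} collects the auxiliary lemmas. In Section \ref{SecMain}
we prove Theorem \ref{ThmMain} and use it to extend the theorem of Catlin and
Hakim--Sibony to H\"older domains in $\C^2$. Theorem \ref{ThmSharp} is proved in
Section \ref{SecSharp}.

\section{Background}\label{SecBackground}
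From here through the proof of Theorem \ref{ThmMain}, the domain $\Om$ is as in that
theorem. We put $a=1/\alpha$ and
\[K=\C^2\setminus\Om,\qquad D=\C^2\setminus\Oc,\qquad d(z)=\min\{1,\dist(z,\Om)\}.\]
For $X\in\C^2$ let $\partial_X=\sum X_i\,\partial/\partial z_i$, let $\dbar_X$ be its
conjugate, and let $\Lv G(X)=\partial_X\dbar_XG$ be the Levi form of a function $G$.
For smooth $g$ and smooth real $\psi$, direct differentiation gives
\begin{align}\label{EqLevi}
e^{-\psi}\Lv(e^{\psi}|g|^2)(X)={}&|g|^2\Lv\psi(X)+|\partial_Xg+g\,\partial_X\psi|^2
+|\dbar_Xg|^2\\
\nonumber&+2\re\big(\overline{g}\,(\partial_X\dbar_Xg+\partial_X\psi\,\dbar_Xg)\big).
\end{align}

Pseudoconvexity will be used only through the following local maximum principle. It
is known \cite{Slodkowski81,Wermer80}, and we include the short proof.

\begin{lemma}\label{LemMax}
If $G$ is of class $C^2$ and strictly plurisubharmonic near $q\in K$, then $G|_K$ does
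not have a local maximum at $q$. Moreover, $D$ has no bounded component.
\end{lemma}

\begin{proof}
Suppose that $G|_K$ has a local maximum at $q$. Taylor's formula gives a holomorphic
polynomial $P$ with $P(q)=0$ and a ball $B$ centered at $q$ such that
$\re P(z)\leq-c|z-q|^2$ on $K\cap\overline{B}$, with $c>0$. Since $q$ is not isolated
in $K$, the polynomial $P$ is not constant. For small $s>0$ the curves
$\{P=s\}\cap\overline{B}$ lie in $\Om$ and contain points that tend to $q$ as
$s\to0$. Their intersections with $bB$ lie in $bB\cap\{\re P\geq0\}$, a compact subset
of $\Om$. This contradicts the maximum principle on these curves for the
plurisubharmonic function $-\log\dist(\cdot,K)$.

By \eqref{EqGraph}, the closure of any component of $D$ is relatively open in $K$.
A bounded component would therefore give a local maximum of $|z|^2$ on $K$.
\end{proof}

Fix a radial mollifier $\eta$ supported in the unit ball, and let
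$\eta_r(z)=r^{-4}\eta(z/r)$.

\begin{lemma}\label{LemInterior}
If $u$ and $\dbar u$ are locally bounded on an open set, then $u$ is continuous after
a change on a null set. If the closure of $B=B(z,r)$ lies in this open set and
$|z'-z|\leq r/2$, then
\begin{gather}
\label{EqOsc}|u(z')-u(z)|\leq C\frac{|z'-z|}{r}\sup_B|u|+Cr\sup_B|\dbar u|,\\
\label{EqMoll}|u*\eta_r(z)-u(z)|+r|\dbar(u*\eta_r)(z)|+r^2|\nabla\dbar(u*\eta_r)(z)|
\leq Cr\sup_B|\dbar u|.
\end{gather}
\end{lemma}

\begin{proof}
Let $u$ be smooth. Then \eqref{EqOsc} is a consequence of the Cauchy--Pompeiu formula
on the complex line through $z$ and $z'$. The same formula bounds the first term of
\eqref{EqMoll}, because $u*\eta_r(z)$ is an average of means of $u$ over circles
centered at $z$ in complex lines. The other two terms are estimated by
differentiating $(\dbar u)*\eta_r$.

For general $u$, compare $u*\eta_r$ and $u*\eta_{r'}$ with $u*\eta_r*\eta_{r'}$. The
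smooth case shows that the mollifications converge locally uniformly, and the
estimates pass to the limit.
\end{proof}

The next lemma moves the problem to the exterior of $\Om$. Relations of this kind
between a domain and its complement are standard; see, for example,
\cite{ChakrabartiHarrington21,LTShaw19}.

\begin{lemma}\label{LemExterior}
Let $B$ be a ball containing $\Oc$. Let $f$ be a $(0,1)$-form of class $C^k$ on
$\C^2$, $1\leq k\leq\infty$, with $\dbar f=0$ on $\Om$. Suppose that $v$ is a
$(0,1)$-form on $D\cap B$ with measure coefficients such that $\dbar v=\dbar f$ on
$D\cap B$ and $d^{-3}|v|$ has finite mass. Then $\dbar u=f$ has a solution on $\Om$
that lies in $C^l(\Oc)$ for every $l\leq k$ such that $d^{-l-3}|v|$ has finite mass.
If $k=\infty$ and all these masses are finite, then $u\in C^{\infty}(\Oc)$.
\end{lemma}

\begin{proof}
Extend $v$ by zero to $B$. Choose smooth functions $0\leq\xi_{\ep}\leq1$ that vanish
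on $\{d\leq\ep\}$, equal $1$ on $\{d\geq3\ep\}$, and satisfy
$|\nabla\xi_{\ep}|\leq C/\ep$. The mass of $\dbar\xi_{\ep}\wedge v$ tends to $0$, and
$\dbar f=0$ on $\Oc$. Hence $\dbar v=\dbar f$ on all of $B$. By Dolbeault's lemma for
currents there is a distribution $u$ on $B$ with $\dbar u=f-v$. In particular
$\dbar u=f$ on $\Om$.

We have $\Delta u=4\sum\partial(f_i-v_i)/\partial z_i$. Let $\xi\in C_0^{\infty}(B)$
equal $1$ near $\Oc$. Up to a function harmonic near $\Oc$, the distribution $u$ equals
\[\sum_i\Gamma_i*(\xi f_i)-\sum_i\Gamma_i*(\xi v_i),\]
where $\Gamma_i$ is smooth away from $0$ and homogeneous of degree $-3$. The first sum
is of class $C^k$. For the second, let $\vartheta$ be smooth, with $\vartheta=0$ near
$0$ and $\vartheta(x)=1$ for $|x|\geq1$. On $\Om$ the function $\Gamma_i*(\xi v_i)$
agrees with
\[z\mapsto\int_{D\cap B}\Gamma_i(z-y)\,\vartheta\Big(\frac{z-y}{d(y)}\Big)\xi(y)\,v_i(dy).\]
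The $z$-derivatives of order $l$ of this kernel are $O(d(y)^{-l-3})$, uniformly for
$z\in\C^2$. Dominated convergence finishes the proof.
\end{proof}

We end this section by fixing charts and averaging operators. Cover $b\Om$ by finitely
many balls $B_j$, centered on $b\Om$ and of radii $r_j\leq1/6$, such that a
representation \eqref{EqGraph} holds on the concentric ball $6B_j$. Let $\nu_j$ be the
unit vector along the positive $\re z_1$-axis in that representation. H\"older
continuity gives a constant $c_0\in(0,1/2)$ such that
\begin{equation}\label{EqDepth}
d(z+s\nu_j)\geq c_0s^{a}\quad\text{for } z\in K\cap4B_j \text{ and } 0<s\leq c_0.
\end{equation}
In particular, these translates lie in $K$. Choose $\chi_j\in C_0^{\infty}(3B_j)$ with
$0\leq\chi_j\leq1$ and $\chi_j=1$ on $2B_j$. Choose $c_1>0$ such that $8c_1\leq r_j$
and $8c_1|\nabla\chi_j|\leq1$ for all $j$.

Let $\theta$ be the law of $\sum_{i\geq1}2^{-i}Y_i$, where the $Y_i$ are independent
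and uniformly distributed on $[1,2]$. This probability measure on $[1,2]$ is a
translate of the one studied by Fabius \cite{Fabius66}. Define
\[S^j_{\ep}u(z)=\int_1^2u(z+\ep s\nu_j)\,\theta(ds).\]
Separating the term $i=1$ gives
$S^j_{\ep}u(z)=\frac{2}{\ep}\int_{\ep/2}^{\ep}S^j_{\ep/2}u(z+s\nu_j)\,ds$. Hence the
real directional derivative along $\nu_j$ is
\begin{equation}\label{EqRefine}
\frac{\partial}{\partial\nu_j}S^j_{\ep}u(z)
=\frac{2}{\ep}\Big(S^j_{\ep/2}u(z+\ep\nu_j)-S^j_{\ep/2}u\big(z+\tfrac{\ep}{2}\nu_j\big)\Big).
\end{equation}

\section{Proof of Theorem \ref{ThmMain}}\label{SecMain}
By duality, Theorem \ref{ThmMain} will follow from a quantitative form of the Hartogs
phenomenon on $D$. In this section $m\geq1$ is an integer and
\[M=a(m+1)+1.\]

\begin{theorem}\label{ThmHartogs}
For every ball $B\supset\Oc$ there is a constant $C$ with the following property.
Suppose that $u$ is a function on $D$ that vanishes outside $B$, that
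$|\dbar u|\leq d^{-m}$, and that $d^Nu$ is bounded for some $N$. Then
$|u|\leq Cd^{-M}$.
\end{theorem}

The essential point is that $M$ does not depend on $N$. To prove this we maximize a
weighted average of $u$ over all charts and scales. Combining local translations with
a large multiple of $|z|^2$ goes back to Kerzman and Rosay \cite{KerzmanRosay81}, and
the weight $e^{t|z|^2}$ is also the basis of Kohn's proof. This device rules out a
maximum well inside a chart.

At the edge of a chart a different argument is needed, since on a H\"older domain the
depths measured along $\nu_j$ and $\nu_k$ need not be comparable. We show that at such
a maximum the average would vary much faster along $\nu_k$ than along $\nu_j$. In
$\C^2$ this produces a bounded function whose Levi form is large in both complex
directions, and Lemma \ref{LemMax} applies again.

\begin{lemma}\label{LemKey}
For every $N\geq M$ there are constants $C^*,\delta>0$ such that
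\[\sup_Dd^M|u|\leq C^*\Big(1+\sup_{\{d\geq\delta\}}|u|\Big)\]
for every function $u$ on $D$ such that $|\dbar u|\leq d^{-m}$ and $d^Nu$ is bounded.
\end{lemma}

\begin{proof}
Put $L=aN+1$ and $Q=24aL$. We use three parameters, to be fixed in this order: a small
$\beta_0$, a large $t\geq1$, and a small $\ep_0$. The letters $C$ and $c$ denote
positive constants that depend only on $\Om,m,N$ and the choices made in Section
\ref{SecBackground}. Constants $C_t$ may also depend on the three parameters.

Let $E(z)=e^{t|z|^2}$. We require that
\[\ep_0\leq\min\{1/t,\ 1/16,\ c_0/2,\ r_j/6\}\quad\text{for all } j,\]
and that $1/2\leq E(z)/E(z')\leq2$ whenever $d(z)<1$ and $|z-z'|\leq\sqrt{\ep_0}$. Set
\[\delta=c_0\ep_0^{a},\qquad\Lambda=1+\sup_{\{d\geq\delta\}}|u|.\]
For $0<\tau\leq1$ define $W(s)=s^M\min\{1,s/\tau\}^{L-M}$ on $(0,1]$. This function is
increasing and satisfies
\begin{equation}\label{EqW}
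s^L\leq W(s)\leq s^M,\qquad W(\lambda s)\geq\lambda^LW(s)\quad(0<\lambda\leq1).
\end{equation}
No constant below depends on $\tau$ or $u$. Define
\begin{align*}
\cN&=\sup\big\{W(\ep)\chi_j(z)^QE(z)|S^j_{\ep}u(z)|\big\},\\
\cP&=\sup\big\{W(d(z))E(z)|u(z)|:0<d(z)<1\big\}.
\end{align*}
The first supremum is over all $j$, all $z\in K\cap\supp\chi_j$, and all
$0<\ep\leq c_0/2$. Since $W(s)=O(s^L)$ for fixed $\tau$, the number $\cP$ is finite.
By \eqref{EqDepth} we have $S^j_{\ep}u=O(\ep^{-aN})$, so the expression in $\cN$ tends
to $0$ uniformly as $\ep\to0$. As $u$ is continuous, $\cN$ is finite and attained.

It suffices to show that $\cP\leq C_t\Lambda$. The lemma then follows on letting
$\tau\to0$.

\smallskip
\noindent\textit{Step 1: Reduction to $\cN$.}
Points with $d\geq\ep_0$ contribute at most $C_t\Lambda$ to $\cP$. Suppose that
$0<d=d(z)<\ep_0$. Then $\chi_k(z)=1$ for some $k$. For $0<\lambda\leq1/8$, inequality
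\eqref{EqOsc} gives
\[|u(z)|\leq|S^k_{\lambda d}u(z)|+C\lambda\sup_{B(z,d/2)}|u|+Cd^{1-m}.\]
By \eqref{EqW},
\[W(d)E(z)|u(z)|\leq\lambda^{-L}\cN+C\lambda\cP+C_t.\]
Fixing $\lambda$ so that $C\lambda\leq1/2$, we obtain
\begin{equation}\label{EqPN}
\cP\leq C\cN+C_t\Lambda.
\end{equation}
So we must show that $\cN\leq C_t\Lambda$. We assume that $\cN/\Lambda$ exceeds a
sufficiently large constant $C_t$ and derive a contradiction. Under this assumption
\eqref{EqPN} gives $\cP\leq C\cN$.

\smallskip
\noindent\textit{Step 2: Normalization at the maximum.}
Let $\cN$ be attained at the index $j$, the point $p$ and the scale $\ep$. Then
$\ep<\ep_0$ and $d(p)<3\ep_0$. Otherwise the points $p+s\nu_j$, $\ep\leq s\leq2\ep$,
would all lie in $\{d\geq\delta\}$, and we would have $\cN\leq C_t\Lambda$. Put
\[\beta=\chi_j(p)>0,\qquad r=c_1\beta.\]
By the choice of $c_1$ we have $\beta/2\leq\chi_j\leq2\beta$ on $B(p,4r)$. Since $p$
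is within $3\ep_0$ of $b\Om$, there is also an index $k$ with $B(p,4r)\subset2B_k$.

By \eqref{EqDepth} and \eqref{EqW},
\[\cN\leq\frac{2\beta^Q\cP}{W(c_0\ep^a)}\leq C\beta^Q\ep^{-aL}\cN.\]
Therefore
\begin{equation}\label{EqEpsBeta}
\ep\leq C\beta^{24}.
\end{equation}

Let $\varrho=c_0\ep^a/2$ and $u^{\flat}=u*\eta_{\varrho}$. Define
\[g_0=\frac{W(\ep)\beta^Q}{\cN}S^j_{\ep}u,\qquad
g=\frac{W(\ep)\beta^Q}{\cN}S^j_{\ep}u^{\flat}.\]
Then
\begin{equation}\label{EqNormal}
(\chi_j/\beta)^QE|g_0|\leq1\quad\text{on }K\cap B(p,4r),\text{ with equality at }p.
\end{equation}
For $z\in K\cap B(p,4r)$ and $\ep\leq s\leq2\ep$ we have $d(z+s\nu_j)\geq2\varrho$.
Thus $g$ is smooth near $K\cap B(p,4r)$. At these points $z+s\nu_j$, inequality
\eqref{EqMoll} gives
\begin{equation}\label{EqFlat}
|u^{\flat}-u|+|\dbar u^{\flat}|+|\nabla\dbar u^{\flat}|\leq C\varrho^{-m-1}\leq C\ep^{1-M}.
\end{equation}
Since $W(\ep)\leq\ep^M$ and $\cN$ exceeds a large $C_t$, we conclude that
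\begin{equation}\label{EqError}
E\big(|g-g_0|+|\dbar g|+|\nabla\dbar g|\big)\leq\ep\quad\text{on }K\cap B(p,4r).
\end{equation}

\smallskip
\noindent\textit{Step 3: The case $\beta<\beta_0$.}
We show that this case is impossible if $\beta_0$ is small. The required smallness
does not depend on $t$ or $\ep_0$. We work in the unitary coordinates of the $j$th
chart, so that $\nu_j=(1,0)$ and \eqref{EqGraph} holds. Put
\[\kappa=\beta^{12a},\qquad\ell=2\kappa\ep,\qquad U=K\cap B(p,3r),\qquad F=E^2|g|^2.\]
By \eqref{EqEpsBeta} we may assume that $4\ep\leq r$ and $\sqrt{\kappa}\leq r$. We
claim that
\begin{align}
\label{EqA}E|g|\leq C\quad\text{and}\quad E|g_{z_1}|&\leq C/\ep&&\text{on }U,\\
\label{EqB}E|S^k_{\kappa\ep}g|&\leq C\beta&&\text{on }K\cap\overline{B(p,2r)}.
\end{align}

The bound on $g$ follows from \eqref{EqNormal} and \eqref{EqError}. To bound
$g_{z_1}$, apply \eqref{EqRefine} to $u^{\flat}$, and use \eqref{EqFlat} to replace
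$u^{\flat}$ by $u$ on the right side. The points $z+\ep\nu_j$ and $z+\ep\nu_j/2$ lie
in $K\cap B(p,4r)$. So the definition of $\cN$ at scale $\ep/2$ gives
$E|\partial g/\partial x_1|\leq C/\ep$. Now use
$g_{z_1}=\partial g/\partial x_1-g_{\zb_1}$ and \eqref{EqError}.

For \eqref{EqB}, we commute the two averages:
\[S^k_{\kappa\ep}g_0(z)=\frac{W(\ep)\beta^Q}{\cN}
\int_1^2S^k_{\kappa\ep}u(z+\ep s\nu_j)\,\theta(ds).\]
The points $z+\ep s\nu_j$ lie in $K$, and $\chi_k=1$ there. The definition of $\cN$
and \eqref{EqW} give
\[E|S^k_{\kappa\ep}g_0|\leq C\beta^Q\kappa^{-L}=C\beta^{Q/2}.\]
The points $z+s\nu_k$, $0\leq s\leq\ell$, lie in $U$, so replacing $g_0$ by $g$ costs
at most $C\ep\leq C\beta$. This proves \eqref{EqB}.

Call a point $q\in K\cap\overline{B(p,2r)}$ \emph{large} if $F(q)\geq1/2$. For a large
point, \eqref{EqB} yields $s\in[0,\ell]$ with
\begin{equation}\label{EqJump}
E(q)\,|g(q+s\nu_k)-g(q)|\geq1/2.
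\end{equation}
This has two consequences. First, by \eqref{EqA} and \eqref{EqError}, the derivatives
$g_{z_1}$ and $\dbar g$ contribute at most $C\ell/\ep=2C\kappa$ to the left side of
\eqref{EqJump}. The rest must come from $g_{z_2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{EqFast}
\frac1{\ell}\int_0^{\ell}\big(E^2|g_{z_2}|^2\big)(q+s\nu_k)\,ds\geq\frac{c}{\kappa^2\ep^2}.
\end{equation}
Second,
\begin{equation}\label{EqNear}
d(q)\leq\kappa.
\end{equation}
Indeed, if $d(q)>\kappa$, then the closed ball of radius $\kappa\sqrt{\ep}$ about $q$
lies in $U$, and $E$ is comparable to $E(q)$ on it. Inequality \eqref{EqOsc} on this
ball would bound the left side of \eqref{EqJump} by $C\sqrt{\ep}$. By
\eqref{EqEpsBeta} this is less than $1/2$.

We now construct two bounded functions with large Levi form at large points. The first
handles the $z_2$-direction. Apply \eqref{EqLevi} with $\psi=2t|z|^2$. By \eqref{EqA},
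\eqref{EqError} and $t\ep\leq1$, we have on $U$
\begin{gather*}
\Lv F(X)\geq E^2|\partial_Xg+g\,\partial_X\psi|^2-C|X|^2,\\
E|\partial_Xg+g\,\partial_X\psi|\geq E|g_{z_2}||X_2|-C\ep^{-1}|X|.
\end{gather*}
Multiplying the nonnegative term in the first line by $\ep^2\leq1$, we get
\begin{equation}\label{EqLeviF}
\Lv F(X)\geq\tfrac12\ep^2E^2|g_{z_2}|^2|X_2|^2-C|X|^2\quad\text{on }U.
\end{equation}
Let
\[\Psi(z)=\frac1{\ell}\int_0^{\ell}F(z+s\nu_k)\,ds.\]
This function is smooth near $K\cap\overline{B(p,2r)}$, and $0\leq\Psi\leq C$ on that
set. By \eqref{EqLeviF} and \eqref{EqFast},
\begin{equation}\label{EqLeviPsi}
\Lv\Psi(X)\geq c\kappa^{-2}|X_2|^2-C|X|^2\quad\text{at every large point.}
\end{equation}

The second function handles the $z_1$-direction. Consider the closed bidisc
\[\Pi=\{|z_1-p_1|\leq r,\ |z_2-p_2|\leq\sqrt{\kappa}\}\subset\overline{B(p,2r)}.\]
If $q\in\Pi$ is large, then \eqref{EqNear} and the H\"older continuity of $\gamma$
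show that $q_1$ belongs to the compact set
\[\Sigma=\{z_1:|z_1-p_1|\leq r,\ |\re z_1-\gamma(\im z_1,p_2)|\leq C\kappa^{\alpha/2}\}.\]
Since $\kappa^{\alpha/2}=\beta^6$, the area of $\Sigma$ is at most $C\beta^6$. Choose
a smooth function $0\leq\sigma\leq1$, supported in $\{|z_1-p_1|<1\}$, with $\sigma=1$
on $\Sigma$ and $\int\sigma\leq C\beta^6$. Put
\[h(z_1)=\frac{2}{\pi\beta^{3}}\int_{\C}\sigma(\zeta)\log|z_1-\zeta|\,dA(\zeta).\]
The Cauchy--Schwarz inequality gives $|h|\leq C$ on $\Pi$. Moreover,
\begin{equation}\label{EqLevih}
\Lv h(X)=\beta^{-3}|X_1|^2\quad\text{at every large point of }\Pi.
\end{equation}

Choose $c_2>0$ and $C_2$, independent of $\beta$ and of the three parameters, such
that $c_2(\Psi+|h|)\leq1/10$ and $F\leq C_2-1$ on $K\cap\Pi$. Define
\[G=F+c_2(\Psi+h)-C_2\Big(\frac{|z_1-p_1|^2}{r^2}+\frac{|z_2-p_2|^2}{\kappa}\Big).\]
By \eqref{EqNormal} and \eqref{EqError} we have $G(p)\geq(1-\ep)^2-1/10\geq3/4$, while
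$G<0$ on $K\cap b\Pi$. So the maximum of $G$ over $K\cap\Pi$ is attained at an
interior point $q$ of $\Pi$. Since $F(q)\geq G(q)-1/10$, the point $q$ is large. By
\eqref{EqLeviF}, \eqref{EqLeviPsi} and \eqref{EqLevih}, at $q$ we have
\[\Lv G(X)\geq(c\beta^{-3}-C\beta^{-2})|X_1|^2+(c\kappa^{-2}-C\kappa^{-1})|X_2|^2.\]
For small $\beta_0$ this form is positive definite, which contradicts Lemma
\ref{LemMax}. We now fix such a $\beta_0$.

\smallskip
\noindent\textit{Step 4: The case $\beta\geq\beta_0$.}
On $B(p,4r)$ put
\[\psi=2t|z|^2+2Q\log(\chi_j/\beta),\qquad G=e^{\psi}|g|^2-|z-p|^2.\]
By \eqref{EqNormal} and \eqref{EqError}, we have $e^{\psi}|g|^2\leq1+C\ep$ on
$K\cap\overline{B(p,r)}$ and $G(p)\geq1-2\ep$. Also $r\geq c_1\beta_0$. Hence, if
$\ep_0$ is small enough, the maximum of $G$ over $K\cap\overline{B(p,r)}$ is attained
at a point $q\in B(p,r)$, and $e^{\psi}|g|^2\geq1/2$ at $q$.

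The first and second derivatives of $\log\chi_j$ on $B(p,r)$ are bounded in terms of
$\beta_0$. So \eqref{EqLevi}, \eqref{EqError} and $t\ep\leq1$ give
\[\Lv G(X)\geq(t-C')|X|^2\quad\text{at }q,\]
where $C'$ depends on $\beta_0$ but not on $t$ or $\ep_0$. We fix $t>C'$ and then
$\ep_0$. This contradicts Lemma \ref{LemMax} once more, and the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmHartogs}]
We may assume that $N\geq M$. By Lemma \ref{LemKey}, the function $d^Mu$ is bounded.
We can therefore apply that lemma again with $N=M$. This gives constants $C^*$ and
$\delta$ that no longer depend on $u$. It remains to bound $\sup_{\{d\geq\delta\}}|u|$
uniformly.

Suppose that there are functions $u_i$, satisfying the hypotheses of the theorem, with
$\lambda_i=\sup_{\{d\geq\delta\}}|u_i|\to\infty$. For large $i$ we have
$|u_i/\lambda_i|\leq2C^*d^{-M}$, and $\dbar u_i/\lambda_i\to0$ locally uniformly on
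$D$. By \eqref{EqOsc} the functions $u_i/\lambda_i$ are equicontinuous on compact
subsets of $D$. A subsequence converges locally uniformly to a holomorphic function.
This function vanishes outside $B$, but not on all of the compact set
$\{d\geq\delta\}\cap\overline{B}$. That is impossible, because $D$ has no bounded
component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Extend $f$ to a compactly supported form on $\C^2$ of the same smoothness. For
$v=v_1d\zb_1+v_2d\zb_2$ write
\[Tv=\frac{\partial v_2}{\partial\zb_1}-\frac{\partial v_1}{\partial\zb_2},\]
so that $\dbar v=Tv\,d\zb_1\wedge d\zb_2$. Put $\phi=Tf$. This function vanishes on
$\Om$.

To prove i, let $\mathcal{Y}$ be the Fr\'echet space of measurable functions $y$ on
$D$ for which all the seminorms
\[\|y\|_m=\int_{D\cap\{|z|<m\}}|y|\,d^{-m}\,dV\]
are finite. Here $m$ runs over the integers such that $\Oc\subset\{|z|<m\}$. Let
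$\mathcal{X}$ be the space of forms $v$ with $v_1,v_2,Tv\in\mathcal{Y}$, where $Tv$ is
taken in the sense of distributions on $D$. It is a Fr\'echet space with the seminorms
$\|v_1\|_m+\|v_2\|_m+\|Tv\|_m$. Since $\phi$ vanishes to infinite order on $\Oc$, we
have $\phi\in\mathcal{Y}$. By Lemma \ref{LemExterior}, it is enough to prove that
$T:\mathcal{X}\to\mathcal{Y}$ is onto.

We use the following form of the open mapping theorem (see the proof of
\cite[Theorem 2.11]{Rudin}). A continuous linear map between Fr\'echet spaces is onto
if the closure of the image of every neighborhood of $0$ is a neighborhood of $0$. Let
$V_m$ be the unit ball of the $m$th seminorm of $\mathcal{X}$. By the bipolar theorem,
it suffices to show that the polar of $T(V_m)$ is equicontinuous.

An element of this polar is given by a function $u$ on $D$ with bounded support such
that $d^Nu$ is bounded for some $N$, and
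\[\Big|\int_Du\,Tv\,dV\Big|\leq\|v_1\|_m+\|v_2\|_m+\|Tv\|_m\qquad(v\in\mathcal{X}).\]
By the Hahn--Banach theorem there are functions $\mu_1,\mu_2,\mu_3$, bounded by
$d^{-m}$ and vanishing for $|z|\geq m$, such that
\[\int_D(u-\mu_3)\,Tv\,dV=\int_D(\mu_1v_1+\mu_2v_2)\,dV.\]
Taking $v$ smooth with compact support in $D$, we find that
$|\dbar(u-\mu_3)|\leq2d^{-m}$ and that $u-\mu_3$ is holomorphic for $|z|>m$. As it has
bounded support, $u-\mu_3$ vanishes there. Theorem \ref{ThmHartogs} now gives
$|u|\leq Cd^{-M}$, with $C$ independent of $u$. Also $u=0$ for $|z|>m$. Hence the
polar is equicontinuous, and i is proved.

To prove ii, let $m=l+3$, so that $M\leq k-1$. The function $\phi$ is of class
$C^{k-1}$ and vanishes on $\Om$, so $|\phi|\leq Cd^{M}$. Fix a ball $B\supset\Oc$. For
$\varphi\in C_0^{\infty}(D\cap B)$, Theorem \ref{ThmHartogs} and homogeneity give
\[\Big|\int\phi\,\varphi\,dV\Big|\leq C\sup d^M|\varphi|\leq C\sup d^m|\dbar\varphi|.\]
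The Hahn--Banach and Riesz theorems yield a form $v$ on $D\cap B$ with measure
coefficients such that $Tv=\phi$ and $d^{-m}|v|$ has finite mass. Lemma
\ref{LemExterior} completes the proof.
\end{proof}

The next two corollaries extend results of Catlin \cite{Catlin80} and Hakim and Sibony
\cite{HakimSibony80} from smooth domains to H\"older domains in $\C^2$. Once Theorem
\ref{ThmMain} is available, the arguments are the classical ones.

\begin{corollary}\label{CorExistence}
For a bounded domain $\Om\subset\C^2$ with H\"older boundary, the following are
equivalent:
\begin{itemize}
\item[i.] $\Om$ is pseudoconvex;
\item[ii.] every $\dbar$-closed form in $C^{\infty}_{(0,1)}(\Oc)$ belongs to
$\dbar C^{\infty}(\Oc)$;
\item[iii.] $\Om$ is the domain of existence of a function in $A^{\infty}(\Om)$.
\end{itemize}
\end{corollary}

\begin{proof}
Theorem \ref{ThmMain} shows that i implies ii, and iii implies i because domains of
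holomorphy are pseudoconvex. Assume ii, and let $p\notin\Oc$. Put $y_i=z_i-p_i$ and
$e_i=\overline{y_i}/|y|^2$. The form $f=e_1\dbar e_2-e_2\dbar e_1$ is $\dbar$-closed
and smooth near $\Oc$. It satisfies $\dbar e_1=-y_2f$ and $\dbar e_2=y_1f$. Solve
$\dbar u=f$ in $C^{\infty}(\Oc)$. Then $g_1=e_1+y_2u$ and $g_2=e_2-y_1u$ belong to
$A^{\infty}(\Om)$, and
\begin{equation}\label{EqBezout}
(z_1-p_1)g_1+(z_2-p_2)g_2=1.
\end{equation}

Let $B$ be a ball with rational center and radius that meets $b\Om$, let $V$ be a
component of $B\cap\Om$, and let $N$ be a positive integer. Consider the set of
functions in $A^{\infty}(\Om)$ whose restrictions to $V$ extend holomorphically to $B$
with bound $N$. By Montel's theorem this set is closed in the Fr\'echet space
$A^{\infty}(\Om)$. If it had an interior point, then every function in
$A^{\infty}(\Om)$ would extend from $V$ to $B$. This contradicts \eqref{EqBezout} for
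a point $p\in B\setminus\Oc$, and such a point exists by \eqref{EqGraph}. By Baire's
theorem some function lies in none of these countably many sets. Its domain of
existence is $\Om$.
\end{proof}

\begin{corollary}
Let $\Om$ be a bounded pseudoconvex domain in $\C^2$ with H\"older boundary. Then
$A^{\infty}(\Om)$ is dense in $\mathcal{O}(\Om)$ for uniform convergence on compact
sets.
\end{corollary}

\begin{proof}
The algebra $A^{\infty}(\Om)$ contains the coordinates and is closed under
differentiation. So the Cartan--Thullen argument, together with Corollary
\ref{CorExistence}.iii, shows that the $A^{\infty}(\Om)$-hull in $\Om$ of a compact
set is compact. Hence every compact subset of $\Om$ lies in an analytic polyhedron,
relatively compact in $\Om$, that is defined by functions in $A^{\infty}(\Om)$. By the
Oka--Weil theorem, a function holomorphic on $\Om$ is a uniform limit on that compact
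set of polynomials in these functions and the coordinates.
\end{proof}

\section{Proof of Theorem \ref{ThmSharp}}\label{SecSharp}
We construct a Hartogs domain whose fibers are slightly larger over many very small
discs. This way of forcing bounded functions to have small Taylor coefficients comes
from Sibony \cite{Sibony75,Sibony80}; see also Berndtsson \cite{Berndtsson93}. The
task here is to keep the data smooth while respecting a given modulus of continuity.
In this section the coordinates on $\C^2$ are $(z,w)$.

\begin{proof}[Proof of Theorem \ref{ThmSharp}]
For $j\geq1$ put
\[R_j=2^{-j-3},\qquad\zeta_j=\frac{z-2^{-j}}{R_j},\qquad\Delta_j=\{z:|\zeta_j|<2\}.\]
The discs $\Delta_j$ have disjoint closures and lie in $\{|z|\leq5/8\}$. Since
$\omega$ is increasing and is not $O(r^{1/(2j)})$, we can choose an integer $n_j\geq2$
so large that $\delta_j=(2/3)^{n_j}$ satisfies
\begin{equation}\label{EqChoice}
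\omega(\delta_j)\geq\delta_j^{1/(2j)}\qquad\text{and}\qquad
n_j\delta_j^{1/(2j)}\leq2^{-j}R_j.
\end{equation}
Let $k_j=\lceil\delta_j^{-1/j}\rceil$. By \eqref{EqChoice},
\begin{equation}\label{EqSizes}
\frac{n_j}{k_jR_j}\leq2^{-j}\omega(\delta_j),\qquad R_j^{-1}\leq k_j,\qquad
\delta_j\leq2^{-2j^2}.
\end{equation}

Define the subharmonic functions
\[V_j(z)=\frac1{2k_j}\log\max\{|\zeta_j^{n_j}-1|,\ \delta_j\}.\]
Each $V_j$ is harmonic where $|\zeta_j|>3/2$. On $\{|z|\leq2\}$ we have
\[|V_j|\leq\frac{Cn_j}{k_jR_j},\qquad|\nabla V_j|\leq\frac{n_j}{k_jR_j\delta_j}
\quad\text{almost everywhere}.\]
For the second bound, consider the cases $|\zeta_j|^{n_j}\leq2$ and
$|\zeta_j|^{n_j}>2$ separately. By \eqref{EqSizes} and the concavity of $\omega$,
\[|V_j(z)-V_j(z')|\leq C2^{-j}\omega(\delta_j)\min\Big\{1,\frac{|z-z'|}{\delta_j}\Big\}
\leq C2^{-j}\omega(|z-z'|).\]
Thus $V=\sum V_j$ converges uniformly on $\{|z|\leq2\}$ and has modulus of continuity
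$C\omega$. It is subharmonic, and it is harmonic near $|z|=1$. Therefore
\[\Om=\{(z,w):|z|<1,\ |w|<e^{-V(z)}\}\]
is a bounded pseudoconvex domain. Its boundary is of class $C^{\omega}$ at points with
$|z|<1$. At points with $|z|=1$ the boundary is smooth or is a transversal corner, so
it is Lipschitz there. Hence the whole boundary is of class $C^{\omega}$.

On $\Delta_j$ the function $V-V_j$ is harmonic and bounded independently of $j$. Write
$V-V_j=\re H_j$, with $H_j$ holomorphic on $\Delta_j$ and real at its center. Then
$|H_j^{(l)}|\leq C_lR_j^{-l}$ for $|\zeta_j|\leq1$. Put $g_j=(we^{H_j(z)})^{k_j}$. At
points of $\Om$ with $|\zeta_j|\leq1/2$ we have $|g_j|\leq e^{-k_jV_j}<2$.

Choose $\phi\in C_0^{\infty}(\{|\zeta|<1/2\})$ with $\int\phi\,dA=\pi$. Choose
$\xi\in C_0^{\infty}(\C)$ with $\xi(x)=x$ for $|x|\leq2$. Define
\[f=\sum_{j\geq1}\delta_j^{1/4}\,\xi(g_j)\,\phi(\zeta_j)\,d\overline{\zeta_j}.\]
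By \eqref{EqSizes}, the $C^l(\C^2)$-norm of the $j$th term is at most
\[C_l\,\delta_j^{1/4}(k_j/R_j)^{l+1}\leq C_l'\,\delta_j^{1/4-(2l+2)/j},\]
and this is summable in $j$. So $f$ is smooth on $\C^2$. On $\Om$ it is a multiple of
$d\zb$ whose coefficient is holomorphic in $w$. Hence $\dbar f=0$ on $\Om$.

Suppose that $\dbar u=f$ on $\Om$ and $|u|\leq C_0$. Then $u$ is smooth in $\Om$ and
holomorphic in $w$. Fix $j$, and drop it from the notation. Let $u_k(z)$ be the Taylor
coefficient of $w^k$ in $u$. Regard $U=\delta^{-1/4}e^{-kH}u_k$ as a function of
$\zeta$ on $\{|\zeta|<2\}$. Comparing coefficients of $w^k$ and using Cauchy's
estimate, we get
\begin{equation}\label{EqU}
\frac{\partial U}{\partial\overline{\zeta}}=\phi,\qquad
|U|\leq C_0\,\delta^{-1/4}\max\{|\zeta^n-1|,\ \delta\}^{1/2}.
\end{equation}
Stokes' theorem and the residue theorem give
\[\frac1{\pi}\int\frac{\phi(\zeta)}{1-\zeta^n}\,dA(\zeta)
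=\frac1{2\pi i}\int_{|\zeta|=3/2}\frac{U(\zeta)}{1-\zeta^n}\,d\zeta
+\frac1n\sum_{\zeta^n=1}\zeta\,U(\zeta).\]
On the circle $|\zeta|=3/2$ we have $|\zeta^n-1|\geq1/(2\delta)$. So by \eqref{EqU}
both terms on the right are $O(\delta^{1/4})$, and they tend to $0$ as $j\to\infty$.
The left side tends to $1$. This contradiction shows that $\dbar u=f$ has no bounded
solution.
\end{proof}

\end{document}
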